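\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\nil}{\mathsf{nil}}
\newcommand{\start}{\mathrm{start}}
\newcommand{\halt}{\mathrm{halt}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ptr}{\operatorname{ptr}}
\newcommand{\free}{\operatorname{free}}
\newcommand{\Snap}{\operatorname{Snap}}
\newcommand{\Run}{\mathit{Run}}
\newcommand{\Peb}{\mathit{Peb}}
\newcommand{\CC}{\mathbb{C}}
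\newcommand{\ol}{\overline}

\title{Robust and Truly Supercritical Space-Width Trade-offs\\
for Resolution and Polynomial Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct CNF formulas of constant width and polynomial size over $n$
variables that have resolution refutations of width~$\ell$, but for which every
refutation of width up to $n^{1-\varepsilon}$ needs clause space
$n^{\Omega(\ell)}$. With clauses of logarithmic width, a lower bound of
$2^{\Omega(\ell)}$ holds up to width $\Omega(n)$. The same bounds hold for
monomial space versus degree in polynomial calculus resolution over any field.
The trade-off in [Berkholz and Nordstr\"om~'16] tolerated only a width increase
by a factor $o(\log n)$, and its space bound did not exceed the formula size. As
a consequence we obtain polynomial-size formulas with refutations of length
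$n^{O(k)}$ for which space or depth below $n^k$ forces length $2^{\Omega(n)}$.
The proof condenses the run of a two-stack program by storing its stacks as
hashed linked lists.
\end{abstract}

\section{Introduction}

Proof complexity asks what resources are needed to certify that a formula in
conjunctive normal form (CNF) is unsatisfiable. When several resources are
measured, a proof that is economical in one of them may have to be wasteful in
another. This paper is about how much memory a proof can be forced to use when
its lines are required to be narrow.

\subsection{Resolution Length, Width, and Space}

A resolution refutation derives the empty clause from the clauses of a formula.
Its \emph{length} is the number of clauses, its \emph{width} is the size of the
largest clause~\cite{BW01}, and its \emph{clause space} is the number of clauses
that have to be in memory at the same time~\cite{ET01}. Every unsatisfiable
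formula over $n$ variables has a refutation of width at most~$n$, depth at
most~$n$, and space at most $n+2$. A refutation of width~$\ell$ never needs more
than $n^{O(\ell)}$ clauses, which also bounds its space.

For formulas with bounded clause size, small space implies small
width~\cite{AD08}. The converse fails, since some formulas refutable in constant
width need space $\Omega(n/\log n)$~\cite{BN08}. In the stronger system
\emph{polynomial calculus resolution} (PCR)~\cite{CEI96,ABRW02}, the roles of
width and clause space are played by degree and monomial space.

\subsection{Resolution Trade-offs}

Ben-Sasson~\cite{Ben09} showed that width and space cannot always be minimized
together, and trade-offs between length and space were proved in~\cite{BN11}. In
these results space stays below its linear worst-case bound. A trade-off is
\emph{supercritical} if restricting one measure drives the other above its
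worst-case bound. Following~\cite{dRFJNP25}, it is \emph{truly} supercritical if
this is so even when the worst case is expressed in terms of formula size. Beame,
Beck, and Impagliazzo~\cite{BBI16} and Beck, Nordstr\"om, and Tang~\cite{BNT13}
proved such trade-offs between length and space, with a quasipolynomial penalty
in length. Razborov~\cite{Raz16} introduced \emph{hardness condensation} to proof
complexity and obtained supercritical trade-offs between width and tree-like
length or depth.

The work closest to ours is that of Berkholz and Nordstr\"om~\cite{BN20}. For
$6\le\ell\le n^{1/2-\varepsilon}$ they found $n$-variable formulas refutable in
width~$\ell$ for which width $o(\ell\log n)$ requires space $n^{\Omega(\ell)}$.
These formulas have $n^{\Theta(\ell)}$ clauses, and the space bound is smaller
than their size. Berkholz and Nordstr\"om asked three questions.
\begin{enumerate}
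\item Does the lower bound survive in much larger width, perhaps up to $o(n)$?
They pointed to the range $n^{1-\varepsilon}/\ell$ known for depth~\cite{Raz16}.
\item Can the space be superlinear in the formula size? Using~\cite{Ber12}, they
observed that this must happen at minimal width unless
$\mathsf{PSPACE}=\mathsf{EXPTIME}$.
\item Is there such a trade-off between monomial space and degree?
\end{enumerate}

Later progress has concerned depth rather than space. Trade-offs between length
and depth that are supercritical in the number of variables appear
in~\cite{FPR22,BT26}. Berkholz~\cite{Ber12} had a truly supercritical width-depth
trade-off at minimal width, and two recent papers give robust ones. De Rezende et
al.~\cite{dRFJNP25}, building on~\cite{GLNS23}, tolerate a moderate increase in
width. They deduce, for instance, that some formulas of size~$S$ with refutations
of polynomial length~$L$ need depth $S^{2.4}$ in length $L^{1.4}$. G\"o\"os et
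al.~\cite{GMRS25} give 3-CNF formulas refutable in width $O(\log n)$ for which
width~$W$ requires depth $n^{\Omega(\log n/\log W)}$. They deduce that there are
formulas with refutations of length $n^{O(\log n)}$ for which polynomial depth
forces length $\exp(n^{\Omega(1)})$. Depth lower bounds do not imply space lower
bounds, and we know of no earlier answer to any of the three questions.

\subsection{Our Contribution}

We address all three questions with one family of formulas. Throughout the paper,
$W$ is the largest width that the lower bound tolerates, logarithms are binary,
and
\begin{equation}
\lambda=\frac{\log n}{\log (n/W)},\qquad\text{so that}\qquad (n/W)^{\lambda}=n .
\end{equation}

\begin{theorem}\label{thm:main}
There are constants $\delta>0$ and $C$ such that the following holds for all
sufficiently large~$n$. Let $\sqrt n\le W\le\delta n$ and
$C\lambda\le\ell\le W$. Then there is a CNF formula~$F$ with at most $n$
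variables and at most $n^C$ clauses, each of width at most $C\lambda$, such that:
\begin{enumerate}
\item $F$ has a resolution refutation of width at most $\ell$ and length at most
$(n/W)^{\ell}$.
\item Every resolution refutation of $F$ of width at most $W$ has clause space at
least $(n/W)^{\delta\ell}$.
\item Over every field, every PCR refutation of $F$ of degree at most $W$ has
monomial space at least $(n/W)^{\delta\ell}$.
\end{enumerate}
\end{theorem}

By the first item, the space bounds are tight for these formulas up to the
constant in the exponent. Taking $W=n^{1-\varepsilon}$ gives the following.

\begin{corollary}\label{cor:main}
Fix $0<\varepsilon\le 1/2$. For large $n$ and
$C/\varepsilon\le\ell\le n^{1-\varepsilon}$, there are CNF formulas with at most
$n$ variables and $n^C$ clauses of width at most $C/\varepsilon$ that are
refutable in resolution width~$\ell$, but for which width (or PCR degree) at most
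$n^{1-\varepsilon}$ requires space $n^{\delta\varepsilon\ell}$.
\end{corollary}

The case $\varepsilon=1/2$ already implies the main theorem of~\cite{BN20},
except for the finitely many values $\ell<2C$, where the formulas of~\cite{BN08}
suffice. For formulas of size~$S$ our bound reads $S^{\Omega(\ell)}$, so the
second and third questions have affirmative answers. As for the first, the full
bound $n^{\Omega(\ell)}$ holds up to width $n^{1-\varepsilon}$. At width
$W=\delta n$ we get $2^{\Omega(\ell)}$, which is still superpolynomial in the
formula size when $\ell=\omega(\log n)$. We do not obtain the bound
$n^{\Omega(\ell)}$ itself for $W=n^{1-o(1)}$.

Since space is at most depth plus two, Theorem~\ref{thm:main} is also a
width-depth trade-off. Moreover, its range of widths is large enough to be turned
into exponential lower bounds on length.

\begin{theorem}\label{thm:length}
There are constants $\delta>0$ and $C$ such that for all sufficiently large~$n$,
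all $\sqrt n\le W\le\delta n$, and all integers $1\le k\le n$, there is a CNF
formula with at most $2n$ variables and $n^C$ clauses of width at most $C\lambda$
such that:
\begin{enumerate}
\item It has a resolution refutation of length at most $n^{Ck}$.
\item Every resolution refutation of length at most $2^{W/3}$ has clause space at
least $n^k$ and depth at least $n^k-2$.
\item Over every field, every PCR refutation of size at most $2^{W/3}$ has
monomial space at least $n^k$.
\end{enumerate}
\end{theorem}

For constant $k$ and $W=\delta n$, these formulas have refutations of polynomial
length, yet space below $n^k$ forces length $2^{\Omega(n)}$. Here $n^k$ can be
made any fixed power of the formula size. This replaces the quasipolynomial
penalty in~\cite{BBI16,BNT13} by an exponential one. For depth in resolution, it
combines the two features that~\cite{dRFJNP25} and~\cite{GMRS25} achieve
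separately: the depth bound is polynomially related to the optimal length, and
the penalty is exponential.

\subsection{Techniques}

As in~\cite{BN20}, we start from a pebbling formula with $n^{\Theta(k)}$ variables
and simulate it with $n$ recycled variables. The substitution used there keeps
every original clause, so the formula stays large. We instead describe the
pebbling graph by a small program with two stacks of total height~$k$, and write
down axioms only for single instructions.

The stacks are stored as linked lists of \emph{records}, and the address of a
record is its hash value. Some of the variables describe the hash function, and
the others say which addresses hold a live state of the program. An instruction
involves three records, so polynomially many clauses suffice. A refutation can
follow the program while remembering $O(k)$ records, and this gives the upper
bound.

There are far more records than addresses, so every hash function has collisions.
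But hash values are computed through an expander, and a narrow proof never sees a
collision. A record that the proof has not looked at can always be sent to a
fresh address. In particular, a forgotten part of a stack cannot be recovered
from a pointer to it. Each clause or monomial therefore speaks about at most
$3n^{k+1}$ vertices of the pebbling graph. This replaces the loss of a factor
$2^{W}$ per clause in~\cite{BN20}, and it is affordable because the graph can be
chosen to need about $n^{4k}$ pebbles.

Several ingredients come from earlier work. Recycling variables along an
expander, together with a closure operation, is from~\cite{Raz16,BN20}. The
connection between black-white pebbling and the number of variables in memory is
from~\cite{Ben09}. Computations were simulated in narrow resolution, by different
means, in~\cite{Ber12}. To handle PCR we use the reduction operators
of~\cite{Raz98,AR03,MN15}, which we let vary over the course of the refutation.
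Encoding long strings by iterating a supposedly injective map goes back
to~\cite{PWW88}, and hash pointers to~\cite{Mer87}. The way a record picks one of
several candidate addresses is modelled on cuckoo hashing and Bloomier
filters~\cite{PR04,CKRT04}.

\subsection{Organization of This Paper}

Section~\ref{sec:prelims} fixes definitions. Section~\ref{sec:main} derives both
theorems from a condensation lemma for stack programs, which is proved in
Section~\ref{sec:condensation}. Section~\ref{sec:conclusion} lists open problems.
Two lemmas about expanders are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelims}

A \emph{clause} is a disjunction of literals over distinct variables, and a CNF
formula is a set of clauses. For a partial assignment~$\zeta$, we write
$\neg\zeta$ for the clause consisting of all literals that $\zeta$ falsifies.

A \emph{resolution refutation} of $F$ is a sequence of sets of clauses
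$\CC_0=\emptyset,\CC_1,\dots,\CC_\tau$, called \emph{configurations}, with the
empty clause in $\CC_\tau$. Each step adds a clause of~$F$, adds a clause
inferred from the current configuration, or erases clauses. The inference rules
are resolution, which derives $E\lor E'$ from $E\lor x$ and $E'\lor\ol x$, and
weakening. The \emph{length} is the number of additions, the \emph{width} is the
size of the largest clause, and the \emph{clause space} is $\max_t|\CC_t|$. The
\emph{depth} is the length of the longest chain of inferences.

A \emph{PCR refutation} over a field is defined in the same way, with polynomials
in place of clauses. Each variable $x$ has a formal twin~$\ol x$, and we always
evaluate $\ol x$ as $1-x$. A clause is represented by the product of the
negations of its literals, which vanishes exactly when the clause is true. The
further axioms are $x^2-x$, $\ol x^2-\ol x$, and $x+\ol x-1$. One may infer a
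linear combination of two polynomials, or the product of a polynomial with a
variable or a twin. The last configuration must contain~$1$. The \emph{size} is
the total number of monomials in all added polynomials, and the \emph{monomial
space} is the largest number of distinct monomials in a configuration. By the
\emph{degree} of a monomial we mean the number of variables it mentions, with $x$
and $\ol x$ counted as one. This is at most the usual degree, so our lower bounds
hold for the usual notion as well.

We use two standard facts, from~\cite{ABRW02} and~\cite{ET01} respectively.

\begin{observation}\label{obs:sim}
A resolution refutation of width $w$ and clause space $s$ yields a PCR refutation
of degree at most $w+1$ and monomial space $s+O(1)$.
\end{observation}

\begin{observation}\label{obs:depth}
A resolution refutation of width $w$ and depth $D$ yields one of width $w$ and
clause space at most $D+2$.
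\end{observation}

Let $\mathcal D$ be a directed acyclic graph with a unique sink~$z$. The
\emph{pebbling formula} $\Peb_{\mathcal D}$~\cite{BW01} has a variable for each
vertex. It consists of the clause $\ol z$ and, for each vertex~$v$, the clause
saying that $v$ is true if all its predecessors are. In the \emph{black-white
pebble game}, a white pebble may be placed and a black pebble removed at any
time. A black pebble may be placed on~$v$, or a white pebble removed from~$v$,
only when all predecessors of $v$ carry pebbles. The \emph{price} of $\mathcal D$
is the least number of pebbles with which one can get from the empty graph to a
single black pebble on~$z$.

The \emph{pyramid} $\Pi_h$ has as vertices the pairs $(i,j)$ of nonnegative
integers with $i+j\le h$. If $i+j<h$, the predecessors of $(i,j)$ are $(i+1,j)$
and $(i,j+1)$. The other vertices are sources, and the sink is $(0,0)$.

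\begin{theorem}[\cite{Kla85}]\label{thm:klawe}
The black-white pebbling price of $\Pi_h$ is at least $h/2$.
\end{theorem}

We need a semantic version of the statement that a refutation must keep many
variables in memory.

\begin{definition}
A CNF formula $\Phi$ is \emph{$s$-elusive} if for every sequence
$P_0,\dots,P_\tau$ of sets of at most $s$ variables there are total assignments
$A_0,\dots,A_\tau$ such that
\begin{itemize}
\item $A_t$ satisfies every clause of $\Phi$ whose variables all lie in $P_t$, and
\item $A_{t-1}$ and $A_t$ agree on $P_{t-1}\cap P_t$.
\end{itemize}
\end{definition}

The next lemma is essentially due to Ben-Sasson~\cite{Ben09}. We prove it in the
form we need.

\begin{lemma}\label{lem:peb}
If the price of $\mathcal D$ exceeds $s+1$, then $\Peb_{\mathcal D}$ is
$s$-elusive.
\end{lemma}

\begin{proof}
Fix $P_0,\dots,P_\tau$. A \emph{visit} of a vertex $v$ is a maximal interval of
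times $t$ with $v\in P_t$. Apply the following rule as long as possible: mark a
visit of $v$ if it contains a time, called its \emph{justification}, at which all
predecessors of $v$ are in marked visits. Let $A_t(v)=1$ if and only if $t$ lies
in a marked visit of~$v$. These assignments meet all requirements, provided that
no visit of the sink is marked.

Suppose that one is, and play the pebble game as follows. At time~$t$, first
remove the pebbles of the marked visits that ended at time $t-1$. Then place a
white pebble for each marked visit that begins at~$t$. Finally, for each visit
justified at~$t$, replace its white pebble by a black one. This is allowed since
all predecessors carry pebbles. Every pebble is black by the end of its visit, so
it can be removed. Once the sink has a black pebble, leave it there and skip all
further moves on the sink. This pebbles $\mathcal D$ with at most $s+1$ pebbles,
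a contradiction.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

We first describe the objects to be condensed.

\begin{definition}[Stack program]
A \emph{stack program} $\Gamma$ has two stacks, a finite alphabet~$\Sigma$, and a
finite set of states~$Q$, disjoint from~$\Sigma$, with two distinct states
$q_\start$ and $q_\halt$. For each state $q\ne q_\halt$ and each bit~$e$, it has
one instruction of one of these forms:
\begin{itemize}
\item push a given symbol $\sigma$ onto stack $i$ and go to a given state $q'$;
\item pop a symbol $\sigma$ from stack $i$ and go to state $f(\sigma)$, for a
given function $f\colon\Sigma\to Q$.
\end{itemize}
A \emph{snapshot} is a triple $v=(q,\omega_1,\omega_2)$ of a state and two words,
written with the top symbol first. Executing the instruction for $(q,e)$ turns
$v$ into a snapshot~$v^e$. Let $v_\start$ and $v_\halt$ be the snapshots with
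empty stacks and states $q_\start$ and $q_\halt$. A snapshot is \emph{reachable}
if some sequence of bits leads to it from $v_\start$.

The program has \emph{height $k$} if every reachable snapshot has at most $k$
symbols in total, no run from $v_\start$ pops an empty stack or repeats a
snapshot, and $v_\halt$ is the only reachable snapshot with state $q_\halt$. Its
\emph{run formula} $\Run_\Gamma$ then has one variable for each reachable
snapshot, and the clauses
\begin{equation}
v_\start,\qquad \ol{v}\lor v^0\lor v^1\quad(v\ne v_\halt),\qquad \ol{v_\halt}.
\end{equation}
\end{definition}

The following lemma is our main technical result. It is proved in
Section~\ref{sec:condensation}.

\begin{lemma}[Condensation lemma]\label{lem:condense}
There are constants $\delta_0>0$ and $C_0\ge1$ such that the following holds for
all sufficiently large~$n$. Let $\sqrt n\le W\le\delta_0n$, and let $\Gamma$ be a
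stack program of height $k\ge1$ with $|Q|,|\Sigma|\le n^{10}$. Then there is a
CNF formula $F$ with at most $n$ variables and $n^{C_0}$ clauses of width at most
$C_0\lambda$ such that:
\begin{enumerate}
\item $F$ has a resolution refutation of width at most $C_0k\lambda$ and length
at most $n^{C_0k}$.
\item If $\Run_\Gamma$ is $s$-elusive, then over every field, every PCR
refutation of $F$ of degree at most $2W$ has monomial space greater than
$s/(3n^{k+1})$.
\end{enumerate}
\end{lemma}

We apply it to a program that walks through a large pyramid.

\begin{lemma}\label{lem:program}
For all positive integers $B,k$ with $B^k\ge8$, there is a stack program of
height~$k$ with $B^2$ symbols and $O(kB^2)$ states whose run formula is
$(B^k/4)$-elusive.
\end{lemma}

\begin{proof}
Let $h=B^k-1$. A symbol is a pair of digits in base~$B$. Thus $k$ symbols on
stack~1, with the least significant on top, represent two counters
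$(i_0,i_1)\in\{0,\dots,h\}^2$. The program pushes $k$ copies of $(0,0)$ onto
stack~1 and then works in rounds. The first instruction of a round stores its
bit~$e$ in the state. All other instructions ignore their bit.

In a round, the program moves the $k$ symbols one at a time to stack~2, adding
$1$ to counter~$e$ on the way. If no carry is left, it moves the symbols back and
begins the next round. Otherwise it pops all $k$ symbols and halts. A state
records the phase, the position, the bit~$e$, the carry, and at most one symbol,
so there are $O(kB^2)$ states. Every completed round increases $i_0+i_1$, so no
snapshot repeats, and the program has height~$k$.

For a reachable snapshot~$v$, let $\phi(v)$ be the pair of counters at the first
beginning of a round at or after~$v$. This does not depend on the bits. We leave
$\phi(v)$ undefined if the program halts first.

By Theorem~\ref{thm:klawe} and Lemma~\ref{lem:peb}, $\Peb_{\Pi_h}$ is
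$(B^k/4)$-elusive, because $h/2>B^k/4+1$. Given sets $P_t$ of at most $B^k/4$
snapshots, take assignments $A'_t$ for the sets $\phi(P_t)\cap\Pi_h$. Put
$A_t(v)=1-A'_t(\phi(v))$ if $\phi(v)$ is a vertex of~$\Pi_h$, and $A_t(v)=0$
otherwise. Then $A_{t-1}$ and $A_t$ agree on $P_{t-1}\cap P_t$.

It remains to check the clauses over~$P_t$. The clause $v_\start$ corresponds to
the sink clause of $\Peb_{\Pi_h}$, and $\ol{v_\halt}$ holds because
$\phi(v_\halt)$ is undefined. Consider $\ol v\lor v^0\lor v^1$. If $v$ does not
begin a round, then $A_t(v)=A_t(v^0)$. If $v$ begins a round with $i_0+i_1<h$,
the clause corresponds to the clause of $\Peb_{\Pi_h}$ for the vertex
$(i_0,i_1)$. If $v$ begins a round with $i_0+i_1\ge h$, then $\phi(v)$ is a
source or lies outside the pyramid, and $A_t(v)=0$ in both cases.
\end{proof}

\begin{proposition}\label{prop:k}
For large $n$, $\sqrt n\le W\le\delta_0n$, and integers $1\le k\le n$, there is a
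formula $F$ with the size bounds and the refutation in Lemma~\ref{lem:condense}
for which resolution width or PCR degree at most $W$ requires space at
least~$n^k$.
\end{proposition}

\begin{proof}
Use Lemma~\ref{lem:program} with $B=n^4$. The program has $n^8$ symbols and
$O(n^9)$ states, so Lemma~\ref{lem:condense} applies. PCR refutations of degree
at most $2W$ have monomial space greater than $n^{4k}/(12n^{k+1})\ge n^{2k}/12$.
By Observation~\ref{obs:sim}, resolution refutations of width at most $W$ have
clause space at least $n^{2k}/12-O(1)$. Both bounds exceed $n^k$ for large~$n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C=C_0$ and $\delta=\min\{\delta_0,1/(2C_0)\}$. Apply
Proposition~\ref{prop:k} with $k=\lfloor\ell/(C_0\lambda)\rfloor\ge1$, so that
$\ell/2\le C_0k\lambda\le\ell$. The refutation has width at most~$\ell$ and
length at most $n^{C_0k}=(n/W)^{C_0k\lambda}\le(n/W)^\ell$. The space lower bound
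is $n^k=(n/W)^{k\lambda}\ge(n/W)^{\delta\ell}$.
\end{proof}

Theorem~\ref{thm:length} follows by the usual combination of XOR substitution and
random restrictions, as in~\cite{Ben09}.

\begin{proof}[Proof of Theorem~\ref{thm:length}]
Take $F$ from Proposition~\ref{prop:k}. Let $F'$ be obtained by replacing each
variable $x$ by $x_1\oplus x_2$ and expanding each clause $E$ into $2^{|E|}$
clauses of width $2|E|$. Since $\lambda\le\log n$, the formula $F'$ has
$n^{O(1)}$ clauses. Each step of the refutation of $F$ involves $O(k\log n)$
variables. By implicational completeness it can be simulated for $F'$ in
$2^{O(k\log n)}$ steps, so $F'$ has a refutation of length $n^{O(k)}$.

For each $x$ independently, choose one of $x_1,x_2$ at random and give it a
random value. This turns $F'$ into~$F$, up to renaming variables and flipping
signs. It turns refutations into refutations without increasing space or depth.
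A clause or monomial that mentions more than $W$ of the pairs $\{x_1,x_2\}$
survives with probability at most $(3/4)^W$. Since $2^{W/3}(3/4)^W<1$, a
refutation of $F'$ of length or size at most $2^{W/3}$ restricts to some
refutation of $F$ of width or degree at most~$W$. Now apply
Proposition~\ref{prop:k}, together with Observation~\ref{obs:depth} for depth.
\end{proof}

\section{Hardness Condensation}\label{sec:condensation}

In this section we prove Lemma~\ref{lem:condense}. Fix $n$, $W$, and $\Gamma$ as
in the lemma, with $\delta_0=2^{-56}$. We make no attempt to optimize constants.

\subsection{Records and Expanders}

Let $V$ be a set of $\lfloor n/3\rfloor$ \emph{addresses}, and let $\nil\notin V$.
There are two kinds of \emph{records}:
\begin{itemize}
\item \emph{cell records} $(\sigma,a)$ with $\sigma\in\Sigma$ and
$a\in V\cup\{\nil\}$;
\item \emph{head records} $(q,a_0,a_1,a_2)$ with $q\in Q$ and
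$a_0,a_1,a_2\in V\cup\{\nil\}$.
\end{itemize}
A cell record is meant to hold a stack symbol and a pointer to the rest of the
stack. In a head record, $a_1$ and $a_2$ point to the two stacks, and $a_0$
points to the previous head record. Let $U$ be the set of all records, so that
$|U|\le n^{13}$. We write $\ptr(u)\subseteq V$ for the set of at most three
addresses that occur in the record~$u$.

Let $d$ be the least power of two with $d\ge448\lambda$, and let
$r=\lceil640W/d\rceil$. Note that $d=O(\lambda)=O(\log n)$. Each record $u$ will
have a set $N(u)$ of $d$ candidate addresses. For $K\subseteq U$, let
$\partial K$ be the set of addresses that lie in $N(u)$ for exactly one $u\in K$.

\begin{lemma}\label{lem:expander}
There are sets $N(u)\subseteq V$ of size~$d$, for $u\in U$, such that
$|\partial K|\ge\frac78d|K|$ for all $K\subseteq U$ with $|K|\le r$.
\end{lemma}

Fix such sets. As in~\cite{BN20}, the \emph{kernel} of $S\subseteq V$ is
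$\ker S=\{u\in U: N(u)\subseteq S\}$. Call $S$ \emph{small} if $|S|\le36W$. The
next lemma is a variant of the closure lemmas in~\cite{AR03,Raz16,BN20} that also
takes pointers into account.

\begin{lemma}\label{lem:closure}
There is a family of subsets of $V$, called \emph{closed}, that contains
$\emptyset$ and $V$ and is stable under intersection, and that has the following
properties. Here $\cl(S)$ denotes the least closed superset of~$S$.
\begin{enumerate}
\item[(a)] If $|S|\le2W$, then $\cl(S)$ is small.
\item[(b)] If $S$ is closed and $u\in\ker S$, then $\ptr(u)\subseteq S$.
\item[(c)] If $T$ is small, then $|\ker T|<n$.
\item[(d)] If $S\subseteq T$, where $S$ is closed and $T$ is small, then there
are pairwise disjoint sets $J_u\subseteq N(u)\setminus S$ with $|J_u|>3d/4$, one
for each $u\in\ker T\setminus\ker S$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}.

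\subsection{The Condensed Formula}

Each address $b$ has three variables $z_b$, $y_{b,0}$, and $y_{b,1}$. For
$S\subseteq V$, let $X_S$ be the set of variables of the addresses in~$S$. The
intended meaning of $y_{b,e}$ is that the run passes through the head record at
address~$b$ and continues with bit~$e$.

The $z$-variables define a hash function $H\colon U\to V$. Let
$g_1,\dots,g_d\in\{0,1\}^d$ be the words of the Hadamard code, which have
pairwise distance $d/2$. For a record~$u$, fix an ordering $b_1,\dots,b_d$ of
$N(u)$, and call $z_{b_1},\dots,z_{b_d}$ the \emph{$z$-variables of~$u$}. We set
$H(u)=b_j$, where $g_j$ is the codeword nearest to $(z_{b_1},\dots,z_{b_d})$,
with ties broken by least index.

\begin{observation}\label{obs:force}
If $J\subseteq N(u)$ and $|J|>3d/4$, then some assignment to $\{z_b:b\in J\}$
forces $H(u)$ to be a fixed element of~$J$, whatever the other variables are.
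\end{observation}

Indeed, choose $b_j\in J$ and copy $g_j$ on the coordinates in~$J$. The distance
to $g_j$ is then less than $d/4$.

Let $u=(q,a_0,a_1,a_2)$ and $u'=(q',a'_0,a'_1,a'_2)$ be head records with
$q\ne q_\halt$, let $c$ be a cell record, and suppose that the instruction for
$(q,e)$ acts on stack~$i$. Given values for the $z$-variables of these three
records, we call $(u,c,u')$ an \emph{$e$-step} if $a'_0=H(u)$,
$a'_{3-i}=a_{3-i}$, and one of the following holds:
\begin{itemize}
\item the instruction pushes $\sigma$ and goes to $q'$, and we have
$c=(\sigma,a_i)$ and $a'_i=H(c)$;
\item the instruction is a pop with function $f$, and we have $c=(\sigma,a'_i)$,
$a_i=H(c)$, and $f(\sigma)=q'$.
\end{itemize}

\begin{definition}[The formula $F$]
Let $u_\start=(q_\start,\nil,\nil,\nil)$. The formula $F$ has the following
clauses, in which $H$ is evaluated under~$\zeta$.
\begin{description}
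\item[Start axioms.] For every assignment $\zeta$ to the $z$-variables of
$u_\start$, the clause
\[
\neg\zeta\lor y_{H(u_\start),0}\lor y_{H(u_\start),1}.
\]
\item[Step axioms.] For all $u,c,u',e$ and every assignment $\zeta$ to the
$z$-variables of $u$, $c$, and $u'$ under which $(u,c,u')$ is an $e$-step and
$H(u)\ne H(u')$, the clause
\[
\neg\zeta\lor\ol y_{H(u),e}\lor y_{H(u'),0}\lor y_{H(u'),1}.
\]
\item[Halting axioms.] For every record $u=(q_\halt,a_0,\nil,\nil)$, every
bit~$e$, and every assignment $\zeta$ to the $z$-variables of~$u$, the clause
\[
\neg\zeta\lor\ol y_{H(u),e}.
\]
\end{description}
\end{definition}

The formula has at most $n$ variables and $O(|U|^32^{3d})=n^{O(1)}$ clauses, each
of width at most $3d+3$. It does not assert that $H$ is injective, and the upper
bound does not need this.

\begin{lemma}\label{lem:upper}
$F$ has a resolution refutation of width at most $(k+3)d+3$ and length
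$n^{O(k)}$.
\end{lemma}

\begin{proof}
A \emph{representation} of a snapshot $(q,\omega_1,\omega_2)$ consists of a head
record $u=(q,a_0,a_1,a_2)$, one cell record for each position of $\omega_1$
and~$\omega_2$, and an assignment $\zeta$ to the $z$-variables of these records.
We require that each cell record has the symbol at its position, and points to
the hash value of the cell record below it, or to $\nil$ if there is none. We
also require that $a_i$ is the hash value of the top cell record of stack~$i$, or
$\nil$ if that stack is empty.

We show that for every representation of a reachable snapshot~$v$ and every
bit~$e$, the clause
\begin{equation}\label{eq:upper}
\neg\zeta\lor\ol y_{H(u),e}
\end{equation}
is derivable. The proof is by induction on the length of the longest run
from~$v$. For $v=v_\halt$ the clause is a halting axiom.

Otherwise, consider the instruction for $(q,e)$. If it pushes $\sigma$ onto
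stack~$i$, let $c=(\sigma,a_i)$. If it pops stack~$i$, let $c$ be the top cell
record of that stack. Branch on the unassigned $z$-variables of~$c$. On each
branch, the definition of an $e$-step $(u,c,u')$ determines a head record~$u'$.
Branch further on the unassigned $z$-variables of~$u'$.

At each leaf we have an assignment $\zeta^*\supseteq\zeta$ that contains the
assignment $\zeta'$ of a representation of $v^e$ with head record~$u'$. By
induction, $\neg\zeta'\lor\ol y_{H(u'),0}$ and $\neg\zeta'\lor\ol y_{H(u'),1}$
are derivable. If $H(u')=H(u)$, one of them is a subclause of
$\neg\zeta^*\lor\ol y_{H(u),e}$. If not, we obtain such a subclause by resolving
both with a step axiom. Weakening and then resolving along the branching tree
gives~\eqref{eq:upper}.

Every assignment $\zeta$ to the $z$-variables of $u_\start$ gives a
representation of $v_\start$. Resolving with the start axiom yields $\neg\zeta$,
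and these $2^d$ clauses resolve to the empty clause.

Each clause used contains only $z$-variables of at most $k+3$ records, and at
most three $y$-variables, which belong to at most two addresses. This bounds the
width. There are at most $|U|^{k+3}n^23^{(k+3)d+4}=n^{O(k)}$ such clauses, and
none has to be derived twice.
\end{proof}

\subsection{Legal Assignments}

Let $S$ be a small closed set. An assignment to $X_S$ determines $H$ on $\ker S$.
It is \emph{collision-free} if $H$ is injective on $\ker S$. In that case we say
that $b\in S$ \emph{holds} the record $u\in\ker S$ if $H(u)=b$, and we decode
addresses inductively as follows.
\begin{itemize}
\item $\nil$ \emph{spells} the empty word.
\item If $b$ holds $(\sigma,a)$ and $a$ spells the word $\omega$, then $b$ spells
the word $\sigma\omega$.
\item If $b$ holds $(q,a_0,a_1,a_2)$ and $a_1,a_2$ spell words
$\omega_1,\omega_2$, then $b$ spells the snapshot $(q,\omega_1,\omega_2)$.
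\end{itemize}
An address spells at most one object. It may spell nothing, for instance if its
pointers lead to an address that holds no record.

Let $\Snap(S)$ be the set of reachable snapshots whose state and stack symbols
all occur in records of $\ker S$. It contains every reachable snapshot that an
address can spell in~$S$. Let $P(S)$ consist of $\Snap(S)$ together with $v^0$
and $v^1$ for all $v\in\Snap(S)\setminus\{v_\halt\}$. A snapshot in $\Snap(S)$ is
determined by the word $\omega_1q\,\omega_2$, padded with blanks to length $k+1$.
By Lemma~\ref{lem:closure}(c), at most $n$ letters are available, including the
blank. Hence
\begin{equation}\label{eq:count}
|P(S)|\le3n^{k+1}.
\end{equation}

Let $A$ be an assignment to the variables of $\Run_\Gamma$. We call $A$
\emph{good for $S$} if it satisfies all clauses of $\Run_\Gamma$ whose variables
lie in $P(S)$.

\begin{definition}
An assignment $\alpha$ to $X_S$ is \emph{legal} with respect to $A$ if:
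\begin{enumerate}
\item[(L1)] It is collision-free.
\item[(L2)] It satisfies every clause of $F$ whose variables lie in $X_S$.
\item[(L3)] Whenever $b\in S$ spells a snapshot $v$ and $\alpha(y_{b,e})=1$, the
snapshot $v$ is reachable, $v\ne v_\halt$, and $A(v^e)=1$.
\end{enumerate}
We write $L^A_S$ for the set of legal assignments.
\end{definition}

The set $L^A_S$ depends only on the values of $A$ on $P(S)$. If $S\subseteq T$
are small closed sets, then every assignment in $L^A_T$ restricts to one in
$L^A_S$, since whatever an address spells in~$S$ it also spells in~$T$. The core
of the argument is that legal assignments can also be extended, and in a
particularly simple way.

\begin{lemma}[Extension lemma]\label{lem:extend}
Let $S\subseteq T$ be small closed sets, and let $A$ be good for~$T$. Then there
is a map $\alpha\mapsto\alpha'$ from $L^A_S$ to $L^A_T$ such that $\alpha'$
extends~$\alpha$, each $z$-variable in $X_T\setminus X_S$ gets a value that does
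not depend on~$\alpha$, and each $y$-variable in $X_T\setminus X_S$ gets a value
that depends only on the $z$-variables in~$X_S$.
\end{lemma}

\begin{proof}
Call the addresses in $S$ and the records in $\ker S$ \emph{old}. Call the other
addresses in $T$ and the other records in $\ker T$ \emph{new}. Take the sets
$J_u$ from Lemma~\ref{lem:closure}(d). They are disjoint and consist of new
addresses. By Observation~\ref{obs:force}, we can fix the new $z$-variables once
and for all so that $H(u)\in J_u$ for every new record~$u$. Then
\begin{equation}\label{eq:oldnew}
\text{a record $u\in\ker T$ is old if and only if $H(u)$ is old,}
\end{equation}
and distinct new records have distinct hash values. Thus $\alpha'$ will
satisfy~(L1). By~\eqref{eq:oldnew} and Lemma~\ref{lem:closure}(b), old addresses
hold only old records, and these point only to old addresses or to $\nil$. So an
old address spells the same object in $T$ as in~$S$, or nothing in both.

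For a new address $b$, define
\begin{equation}\label{eq:newy}
\alpha'(y_{b,e})=
\begin{cases}
1&\text{if $b$ does not spell a snapshot,}\\
A(v^e)&\text{if $b$ spells a reachable snapshot $v\ne v_\halt$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
This value depends only on the $z$-variables. Condition~(L3) holds for new
addresses by definition, and for old addresses because $\alpha$ is legal. Since
$A$ is good for~$T$, we also have:
\begin{quote}
$(*)$ If a new address $b$ spells a reachable snapshot $v$ with $A(v)=1$, then
$\alpha'(y_{b,0})=1$ or $\alpha'(y_{b,1})=1$.
\end{quote}
Indeed, $v\in\Snap(T)$, so the clauses of $\Run_\Gamma$ give $v\ne v_\halt$ and
$A(v^e)=1$ for some~$e$.

To verify (L2), suppose that $\alpha'$ falsifies an axiom with variables
in~$X_T$. The axiom contains all $z$-variables of its records, so these records
lie in $\ker T$. They are not all old, since $\alpha$ satisfies~(L2).

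If it is a halting axiom for~$u$, then $H(u)$ spells $v_\halt$ and
$\alpha'(y_{H(u),e})=1$. This contradicts~(L3).

If it is a start axiom, then $u_\start$ is new and $H(u_\start)$ spells
$v_\start$. Since $A$ is good for~$T$, we have $A(v_\start)=1$. This
contradicts~$(*)$.

So it is a step axiom, for an $e$-step $(u,c,u')$. Suppose that $u'$ is old. Then
its pointer $a'_0=H(u)$ is old, so $u$ is old by~\eqref{eq:oldnew}. The address
$H(c)$ occurs in $u$ or in~$u'$, so $c$ is old as well, which we have excluded.
Hence $u'$ is new. Both $y$-variables of $H(u')$ are false, so
by~\eqref{eq:newy} this address spells a snapshot
$v'=(q',\omega'_1,\omega'_2)$.

We claim that $H(u)$ then spells a snapshot $v$ with $v^e=v'$. The pointer
$a_{3-i}=a'_{3-i}$ spells $\omega'_{3-i}$. For a push, $a'_i$ holds
$c=(\sigma,a_i)$ and spells $\omega'_i$. So $a_i$ spells a word $\omega_i$ with
$\omega'_i=\sigma\omega_i$. For a pop, $a_i$ holds $c=(\sigma,a'_i)$, and so it
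spells $\sigma\omega'_i$. This proves the claim.

Since $\alpha'(y_{H(u),e})=1$, condition (L3) shows that $v$ is reachable and
$A(v')=1$. In particular $v'$ is reachable, and we again contradict~$(*)$.
\end{proof}

\subsection{The Space Lower Bound}

Fix a field. Order the variables so that every $y$-variable is larger than every
$z$-variable. For multilinear monomials without twins, let $M<M'$ if the largest
variable that occurs in exactly one of them occurs in~$M'$. This is a linear
order.

Let $S$ be small and closed. A multilinear monomial over $X_S$ without twins is
\emph{$S$-irreducible} if, as a function on $L^A_S$, it is not a linear
combination of smaller such monomials over~$X_S$. The $S$-irreducible monomials
form a basis of the space of functions on $L^A_S$. For any polynomial $p$ over
$X_S$, possibly with twins, let $R^A_S(p)$ be the unique linear combination of
$S$-irreducible monomials that agrees with $p$ on $L^A_S$. The map $R^A_S$ is
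linear.

\begin{lemma}\label{lem:reduce}
Let $S\subseteq T$ be small closed sets, and let $A$ be good for~$T$. Then
$R^A_T(p)=R^A_S(p)$ for every polynomial $p$ over~$X_S$.
\end{lemma}

\begin{proof}
Legal assignments restrict to legal assignments, so $R^A_S(p)$ agrees with $p$ on
$L^A_T$. It therefore suffices to show that every $S$-irreducible monomial $M$ is
$T$-irreducible.

Suppose instead that $M=\sum_j\gamma_jM_j$ on $L^A_T$, with all $M_j<M$. Apply
the map from Lemma~\ref{lem:extend} as a substitution. It replaces the new
$z$-variables by constants and the new $y$-variables by polynomials in the old
$z$-variables, and it leaves $M$ unchanged. After multilinearization we obtain an
identity over $X_S$ that holds on $L^A_S$.

If $M_j$ contains no new $y$-variable, it becomes zero or a divisor of~$M_j$.
Otherwise, the $y$-variables of each resulting monomial form a proper subset of
those of~$M_j$, so that monomial is smaller than~$M_j$. In both cases only
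monomials smaller than $M$ arise. This contradicts the $S$-irreducibility of~$M$.
\end{proof}

\begin{lemma}\label{lem:lower}
If $\Run_\Gamma$ is $s$-elusive, then $F$ has no PCR refutation of degree at most
$2W$ and monomial space at most $s/(3n^{k+1})$.
\end{lemma}

\begin{proof}
Suppose that $\CC_0,\dots,\CC_\tau$ is such a refutation. For a monomial~$M$, let
$\cl(M)$ be the closure of the set of addresses whose variables or twins occur
in~$M$. By Lemma~\ref{lem:closure}(a), $\cl(M)$ is small for every monomial in
the refutation. Let $P_t$ be the union of the sets $P(\cl(M))$ over all monomials
$M$ in~$\CC_t$. Then $|P_t|\le s$ by~\eqref{eq:count}. Let $A_0,\dots,A_\tau$ be
the assignments provided by elusiveness. Thus $A_t$ is good for $\cl(M)$ whenever
$M$ occurs in~$\CC_t$.

For every monomial $M$ with small closure, put $R_t(M)=R^{A_t}_{\cl(M)}(M)$, and
extend $R_t$ linearly. If $T$ is small and closed and $A_t$ is good for~$T$, then
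every monomial over $X_T$ has its closure inside~$T$. So Lemma~\ref{lem:reduce}
gives
\begin{equation}\label{eq:local}
R_t(p)=R^{A_t}_T(p)\qquad\text{for all polynomials $p$ over $X_T$.}
\end{equation}
We show by induction on $t$ that $R_t(p)=0$ for all $p\in\CC_t$. For $t=0$ there
is nothing to prove.

\emph{Polynomials kept in memory.} Let $p\in\CC_{t-1}\cap\CC_t$. For each
monomial $M$ of~$p$ we have $P(\cl(M))\subseteq P_{t-1}\cap P_t$, where $A_{t-1}$
and $A_t$ agree. Hence $R_t(p)=R_{t-1}(p)=0$. This case covers erasures, and also
the premises of an inference at time~$t$.

\emph{Axioms.} Every axiom $p$ has a monomial $M$ that mentions all its
variables. Let $T=\cl(M)$. Then $p$ vanishes on $L^{A_t}_T$, by~(L2) if it is a
clause of~$F$ and trivially otherwise. So $R_t(p)=0$ by~\eqref{eq:local}.

\emph{Linear combinations.} These are handled by the linearity of~$R_t$.

\emph{Multiplication.} Suppose that $xp$ is inferred from~$p$, where $x$ is a
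variable or a twin. Let $M$ be a monomial of~$p$, and let $T=\cl(xM)$. Since $xM$
occurs in~$\CC_t$, the set $T$ is small and $A_t$ is good for it.
By~\eqref{eq:local}, $R_t(M)$ is a polynomial over $X_T$ that agrees with $M$ on
$L^{A_t}_T$. Using~\eqref{eq:local} twice more,
\[
R_t(xM)=R^{A_t}_T(xM)=R^{A_t}_T\bigl(xR_t(M)\bigr)=R_t\bigl(xR_t(M)\bigr).
\]
Summing over the terms of $p$ gives $R_t(xp)=R_t(xR_t(p))=0$.

This completes the induction, and so $R_\tau(1)=0$. But $\cl(1)=\emptyset$, and
the empty assignment is legal because $F$ has no empty clause. Hence
$R_\tau(1)=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:condense}]
The size bounds were noted after the definition of~$F$. The first item is
Lemma~\ref{lem:upper}, since $d=O(\lambda)$, and the second is
Lemma~\ref{lem:lower}. All implied constants are absolute, so a single $C_0$
bounds them.
\end{proof}

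\section{Concluding Remarks}\label{sec:conclusion}

We have shown that narrow refutations of polynomial-size formulas can require as
much space as counting clauses permits, up to the constant in the exponent. This
remains true when the width may grow to $n^{1-\varepsilon}$, and it holds in PCR
as well as in resolution. Several questions remain.

First, our bound $(n/W)^{\Omega(\ell)}$ weakens as $W$ approaches~$n$. It is
tight for our formulas, but we do not know whether other formulas achieve
$n^{\Omega(\ell)}$ for all widths $o(n)$, as the first question of~\cite{BN20}
asks in its strongest form.

Second, the size $S$ of our formulas is a large fixed power of~$n$, so the
tolerated width is a small power of~$S$. Can the same trade-off be obtained for
formulas of nearly linear size? It would also be good to have an explicit
construction, since our expanders are chosen at random.

Finally, the width-depth trade-offs in~\cite{dRFJNP25,GMRS25} were lifted to
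cutting planes and monotone circuits by methods originating in~\cite{GGKS20}. Our
constant-width formulas are natural inputs for those lifting theorems, but we
have not worked out the resulting bounds. Whether space lower bounds in the
supercritical range can be lifted to cutting planes is a separate question.

\begin{thebibliography}{dRFJNP25}\small

\bibitem[ABRW02]{ABRW02} M.~Alekhnovich, E.~Ben-Sasson, A.~A. Razborov, and
A.~Wigderson. Space complexity in propositional calculus. \emph{SIAM J. Comput.}
31(4), 2002.

\bibitem[AD08]{AD08} A.~Atserias and V.~Dalmau. A combinatorial characterization
of resolution width. \emph{J. Comput. Syst. Sci.} 74(3), 2008.

\bibitem[AR03]{AR03} M.~Alekhnovich and A.~A. Razborov. Lower bounds for
polynomial calculus: Non-binomial case. \emph{Proc. Steklov Inst. Math.} 242,
2003.

\bibitem[BBI16]{BBI16} P.~Beame, C.~Beck, and R.~Impagliazzo. Time-space
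trade-offs in resolution: Superpolynomial lower bounds for superlinear space.
\emph{SIAM J. Comput.} 45(4), 2016.

\bibitem[Ben09]{Ben09} E.~Ben-Sasson. Size-space tradeoffs for resolution.
\emph{SIAM J. Comput.} 38(6), 2009.

\bibitem[Ber12]{Ber12} C.~Berkholz. On the complexity of finding narrow proofs.
\emph{FOCS}, 2012.

\bibitem[BN08]{BN08} E.~Ben-Sasson and J.~Nordstr\"om. Short proofs may be
spacious: An optimal separation of space and length in resolution. \emph{FOCS},
2008.

\bibitem[BN11]{BN11} E.~Ben-Sasson and J.~Nordstr\"om. Understanding space in
proof complexity: Separations and trade-offs via substitutions. \emph{ICS}, 2011.

\bibitem[BN20]{BN20} C.~Berkholz and J.~Nordstr\"om. Supercritical space-width
trade-offs for resolution. \emph{SIAM J. Comput.} 49(1), 2020. Earlier versions
in \emph{ICALP}, 2016, and arXiv:1612.07162.

\bibitem[BNT13]{BNT13} C.~Beck, J.~Nordstr\"om, and B.~Tang. Some trade-off
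results for polynomial calculus. \emph{STOC}, 2013.

\bibitem[BT26]{BT26} S.~Buss and N.~Thapen. A simple supercritical tradeoff
between size and height in resolution. \emph{Inf. Process. Lett.}, 2026.

\bibitem[BW01]{BW01} E.~Ben-Sasson and A.~Wigderson. Short proofs are
narrow---resolution made simple. \emph{J. ACM} 48(2), 2001.

\bibitem[CEI96]{CEI96} M.~Clegg, J.~Edmonds, and R.~Impagliazzo. Using the
Groebner basis algorithm to find proofs of unsatisfiability. \emph{STOC}, 1996.

\bibitem[CKRT04]{CKRT04} B.~Chazelle, J.~Kilian, R.~Rubinfeld, and A.~Tal. The
Bloomier filter: An efficient data structure for static support lookup tables.
\emph{SODA}, 2004.

\bibitem[dRFJNP25]{dRFJNP25} S.~F. de Rezende, N.~Fleming, D.~A. Janett,
J.~Nordstr\"om, and S.~Pang. Truly supercritical trade-offs for resolution,
cutting planes, monotone circuits, and Weisfeiler--Leman. \emph{STOC}, 2025.
arXiv:2411.14267.

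\bibitem[ET01]{ET01} J.~L. Esteban and J.~Tor\'an. Space bounds for resolution.
\emph{Inf. Comput.} 171(1), 2001.

\bibitem[FPR22]{FPR22} N.~Fleming, T.~Pitassi, and R.~Robere. Extremely deep
proofs. \emph{ITCS}, 2022.

\bibitem[GGKS20]{GGKS20} A.~Garg, M.~G\"o\"os, P.~Kamath, and D.~Sokolov.
Monotone circuit lower bounds from resolution. \emph{Theory Comput.} 16(13),
2020.

\bibitem[GLNS23]{GLNS23} M.~Grohe, M.~Lichter, D.~Neuen, and P.~Schweitzer.
Compressing CFI graphs and lower bounds for the Weisfeiler--Leman refinements.
\emph{FOCS}, 2023.

\bibitem[GMRS25]{GMRS25} M.~G\"o\"os, G.~Maystre, K.~Risse, and D.~Sokolov.
Supercritical tradeoffs for monotone circuits. \emph{STOC}, 2025.
arXiv:2411.14268.

\bibitem[Kla85]{Kla85} M.~M. Klawe. A tight bound for black and white pebbles on
the pyramid. \emph{J. ACM} 32(1), 1985.

\bibitem[Mer87]{Mer87} R.~C. Merkle. A digital signature based on a conventional
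encryption function. \emph{CRYPTO}, 1987.

\bibitem[MN15]{MN15} M.~Mik\v{s}a and J.~Nordstr\"om. A generalized method for
proving polynomial calculus degree lower bounds. \emph{CCC}, 2015.

\bibitem[PR04]{PR04} R.~Pagh and F.~F. Rodler. Cuckoo hashing.
\emph{J. Algorithms} 51(2), 2004.

\bibitem[PWW88]{PWW88} J.~B. Paris, A.~J. Wilkie, and A.~R. Woods. Provability of
the pigeonhole principle and the existence of infinitely many primes.
\emph{J. Symb. Log.} 53(4), 1988.

\bibitem[Raz98]{Raz98} A.~A. Razborov. Lower bounds for the polynomial calculus.
\emph{Comput. Complex.} 7(4), 1998.

\bibitem[Raz16]{Raz16} A.~A. Razborov. A new kind of tradeoffs in propositional
proof complexity. \emph{J. ACM} 63(2), 2016.

\end{thebibliography}

\appendix
\section{Appendix}\label{app}

We prove the two expander lemmas from Section~\ref{sec:condensation}. The
arguments follow the pattern of~\cite{AR03,Raz16,BN20}. Recall that $d$ is a
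power of two with $448\lambda\le d<896\lambda$, and that $r=\lceil640W/d\rceil$.
For large $n$ we have $d\le\sqrt n\le W$, and hence $dr\le641W$. For a set $K$ of
records, $N(K)$ and $\ptr(K)$ denote the unions of the sets $N(u)$ and $\ptr(u)$
over $u\in K$.

\begin{proof}[Proof of Lemma~\ref{lem:expander}]
Choose the sets $N(u)$ independently and uniformly among the $d$-element subsets
of~$V$. Fix $K$ of size $j$ with $1\le j\le r$, and reveal its $dj$ neighbours
one at a time. Each is uniform among at least $|V|-d\ge n/4$ addresses. So,
whatever happened before, it repeats an earlier address with probability at most
$4dr/n\le2^{12}W/n$. The probability of at least $dj/16$ repetitions is therefore
at most
\[
2^{dj}\Bigl(\frac{2^{12}W}{n}\Bigr)^{dj/16}
=\Bigl(\frac{2^{28}W}{n}\Bigr)^{dj/16}
\le\Bigl(\frac Wn\Bigr)^{dj/32}\le n^{-14j},
\]
where we used $W/n\le2^{-56}$ and $d\ge448\lambda$. There are at most $n^{13j}$
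sets of size~$j$, and $\sum_{j\ge1}n^{-j}<1$. Hence for some choice we have
$|N(K)|\ge\frac{15}{16}d|K|$ whenever $|K|\le r$. Every address in
$N(K)\setminus\partial K$ lies in at least two of the sets $N(u)$, so
$|\partial K|\ge2|N(K)|-d|K|\ge\frac78d|K|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:closure}]
For $S\subseteq V$ and $u\in K\subseteq U$, let
\[
\free(u,K,S)=N(u)\setminus\bigl(S\cup N(K\setminus\{u\})\cup\ptr(K)\bigr).
\]
Say that $S$ \emph{traps} $K$ if $|\free(u,K,S)|\le3d/4$ for all $u\in K$. The
set $\free(u,K,S)$ can only shrink when $K$ or $S$ grows. So a union of sets
trapped by $S$ is trapped by~$S$, and a set trapped by $S$ is trapped by every
superset of~$S$. Also, $S$ traps every subset of $\ker S$.

Suppose that $S$ traps $K$ and $|K|\le r$. Every address in $\partial K$ lies
in~$S$, in $\ptr(K)$, or in one of the sets $\free(u,K,S)$. Thus
$\frac78d|K|\le|S|+3|K|+\frac34d|K|$. Since $d\ge48$, this gives
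\begin{equation}\label{eq:trap}
|K|\le16|S|/d .
\end{equation}

Define $S$ to be \emph{closed} if $N(K)\cup\ptr(K)\subseteq S$ for every $K$ of
size at most $r$ that $S$ traps. Clearly $V$ is closed, and $\emptyset$ is closed
by~\eqref{eq:trap}. A set trapped by $S\cap S'$ is trapped by both $S$ and~$S'$,
so intersections of closed sets are closed.

(a) Let $|S|\le2W$. By~\eqref{eq:trap}, every set of size at most $r$ trapped by
$S$ has size at most $32W/d\le r/2$. The union of two such sets is therefore
again such a set. So there is a largest one, $K^*$, which contains all the
others. Put $S^*=S\cup N(K^*)\cup\ptr(K^*)$. Then
$|S^*|\le2W+(d+3)\cdot32W/d\le36W$, and it suffices to show that $S^*$ is closed.

Let $S^*$ trap $K$, where $|K|\le r$. By~\eqref{eq:trap} we have
$|K|\le576W/d$, so $|K\cup K^*|\le608W/d\le r$. Moreover,
\begin{align*}
\free(u,K\cup K^*,S)&\subseteq\free(u,K^*,S)&&\text{for }u\in K^*,\\
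\free(u,K\cup K^*,S)&\subseteq\free(u,K,S^*)&&\text{for }u\in K\setminus K^*.
\end{align*}
Hence $S$ traps $K\cup K^*$. It follows that $K\subseteq K^*$, and so
$N(K)\cup\ptr(K)\subseteq S^*$.

(b) If $u\in\ker S$, then $S$ traps $\{u\}$. As $S$ is closed,
$\ptr(u)\subseteq S$.

(c) Let $T$ be small. By~\eqref{eq:trap}, every subset of $\ker T$ of size at
most $r$ has size at most $576W/d<r$. So $\ker T$ has no subset of size~$r$, and
$|\ker T|<r\le n$.

(d) Let $K=\ker T\setminus\ker S$, which has fewer than $r$ elements by the proof
of~(c). No nonempty subset of $K$ is trapped by~$S$, because $S$ is closed and
such a subset would lie in $\ker S$. So if $K$ is nonempty, it has an element $u$
for which $J_u=\free(u,K,S)$ has more than $3d/4$ elements. Remove $u$ from $K$
and repeat. Each $J_u$ is contained in $N(u)\setminus S$. It is also disjoint
from $N(u')$, and hence from $J_{u'}$, for every $u'$ removed later.
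\end{proof}

\end{document}
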